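# Bruhat intervals can have any shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brenti conjectured that the rank numbers of every Bruhat interval in a Weyl group are log-concave. We show that they need not even be unimodal, by computing the rank generating functions of an explicit family of intervals in symmetric groups. More generally, every probability measure on the real line is a limit of rescaled rank distributions of Bruhat intervals in symmetric groups. The same holds for lower intervals in simply-laced Coxeter groups, and hence for the Betti numbers of Schubert varieties in full Kac–Moody flag varieties.

## 1. Introduction

For $u\le v$ in the Bruhat order of a Coxeter group, put
$$F_{u,v}(q)=\sum_{u\le x\le v}q^{\ell(x)-\ell(u)},\qquad P_w(q)=F_{e,w}(q).$$
A basic problem is to determine what shapes these polynomials can have.

### Previous results

In a finite Weyl group, a palindromic $P_w$ is a product of $q$-integers and is therefore log-concave. Burrull [Bu] classified these polynomials in type $B$, and noted that the non-palindromic case is much less understood. For crystallographic groups, Björner and Ekedahl [BE] proved that the coefficients of $P_w$ satisfy $f_i\le f_j$ whenever $i<j\le\ell(w)-i$. For arbitrary intervals there is the following conjecture.

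**Conjecture** (Brenti [Br, Conjecture 2.11]). *In a Weyl group, every $F_{u,v}$ has log-concave coefficients.*

As reported in [Br], this has been verified for $A_n$ and $D_n$ with $n\le5$, for $B_n$ with $n\le 4$, and for $F_4$. Burrull, Gui and Hu [BGH] proved an asymptotic analogue for dominant lower intervals in affine Weyl groups.

Log-concavity fails in the non-crystallographic group $H_3$, although the example in [Br] is unimodal. Unimodality fails in parabolic quotients, by an example of Stanton [Sn]. To my knowledge, no non-unimodal Bruhat interval in a Coxeter group itself was known. Gaetz's recent counterexample [Ga] concerns a different conjecture of Brenti, on $\widetilde R$-polynomials.

### New results

For $m\ge1$, define two elements of $S_{4m+2}$ in one-line notation, with semicolons inserted for readability:
$$u_m=[m+1,m+3,\dots,3m+1;\ \ m,4m+2,\ m-1,4m+1,\ \dots,\ 1,3m+3;\ \ m+2,m+4,\dots,3m+2],$$
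$$v_m=[m+3,m+5,\dots,3m+1,\ 4m+2;\ \ m+1,4m+1,\ m,4m,\ \dots,\ 2,3m+2;\ \ 1,\ m+2,m+4,\dots,3m].$$
For example, $u_1=241635$ and $v_1=462513$. Put
$$I_m=\sum_{k=0}^{m+1}\binom{2m+2-k}{k}q^k,\qquad Y_m=(1+q)^{2m}-(1+q)^{m-1}\bigl(1+(m+1)q\bigr),$$
and let $I_m^*=q^{m+1}I_m(1/q)$ and $Y_m^*=q^{2m}Y_m(1/q)$.

**Theorem A.** *For every $m\ge 1$ we have $u_m<v_m$ and*
$$F_{u_m,v_m}=(1+q)^{3m}(I_m+I_m^*)-(1+q)^{4m+1}+(1+q)Y_mY_m^*.\tag{1}$$
*This polynomial $\sum_j f_jq^j$ is palindromic of degree $4m+1$, and*
$$f_{2m}=f_{2m+1}\le(8m+4)(0.9987)^m\max_jf_j.\tag{2}$$
*In particular, it is not unimodal for $m\ge10^4$.*

Since $S_n$ is a standard parabolic subgroup of $B_n$ and $D_n$, Brenti's conjecture is false in every classical family. The threshold $10^4$ is not optimized.

For a nonzero polynomial $F=\sum f_jq^j$ with nonnegative coefficients, let $X_F$ be the random variable equal to $j$ with probability $f_j/F(1)$. Call a family of such polynomials **universal** if, for every Borel probability measure $\mu$ on $\mathbb R$, there are members $F_N$ and real numbers $\alpha_N,\beta_N$ with $\beta_N\to+\infty$ such that
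$$(X_{F_N}-\alpha_N)/\beta_N\longrightarrow\mu\quad\text{in distribution.}$$

**Theorem B.** *The rank generating functions of Bruhat intervals in symmetric groups form a universal family. This remains true if we require that $u$ and $v$ avoid $321$ and that $[u,v]$ is a lattice.*

**Theorem C.** *The Poincaré polynomials $P_w$ of elements of simply-laced Coxeter groups of finite rank form a universal family.*

The groups in Theorem C are Kac–Moody Weyl groups, so the coefficients of $P_w$ are the even Betti numbers of a Schubert variety in a full flag variety.

**Corollary D.** *For all $k\ge1$ and $C>0$, each of these two families contains a polynomial $\sum f_jq^j$ with indices $i_0<j_1<i_1<\dots<j_k<i_k$ such that*
$$Cf_{j_s}<\min(f_{i_{s-1}},f_{i_s})\qquad(1\le s\le k).$$

*Proof.* Take $\mu$ uniform on $\{0,\dots,k\}$, and consider the intervals of length $\beta_N/2$ centred at $\alpha_N+t\beta_N$. Each contains $\beta_N/2+O(1)$ integers. Its probability tends to $1/(k+1)$ if $t\in\{0,\dots,k\}$, and to $0$ if $t\in\mathbb Z+\frac12$. ∎

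The case of *lower* intervals in *finite* Weyl groups is not settled here, for either log-concavity or unimodality.

The proofs arrange for an interval to consist mostly of several classes of comparable size but different typical rank. This is the phase-coexistence mechanism familiar from statistical mechanics. For a recent many-peaks theorem about flats of matroids, see [DLLW].

## 2. Realizing face lattices as Bruhat intervals

Let $G$ be a finite acyclic digraph without parallel arcs. Given a set $E$ of arcs, call its members **tight** and the other arcs **slack**. Let $G_E$ be obtained from $G$ by adding the reverse of every tight arc. Call $E$ **closed** if no slack arc lies on a directed cycle of $G_E$.

By contracting the strong components of $G_E$ and ordering them topologically, one sees that the following are equivalent:

- $E$ is closed.
- Every arc within a component of $(V(G),E)$ is tight, and contracting these components leaves an acyclic digraph.
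- Some function $V(G)\to\mathbb R$ is constant along tight arcs and strictly increasing along slack arcs.

Thus the closed sets correspond to the faces of the cone
$$C(G)=\operatorname{cone}\{e_x-e_y:\ x\to y\text{ is an arc of }G\}.$$
This is the standard description of faces of order cones; compare [St]. The dimension of the face corresponding to $E$ is
$$\operatorname{rk}E=|V(G)|-\#\{\text{components of }(V(G),E)\}.$$
Put $Z_G(q)=\sum_{E\text{ closed}}q^{\operatorname{rk}E}$.

For $u\in S_n$, let $H(u)$ be the Hasse diagram, directed upwards, of the points $(i,u(i))$ under the componentwise order. We label the point $(i,u(i))$ by $i$. For $z\in(\mathbb R\setminus\mathbb Z)^2$, put
$$h_u(z)=\#\{i:\ i<z_1,\ u(i)>z_2\}.$$
We use the following known facts.

1. The elements covering $u$ in Bruhat order are the $u\cdot(i\,j)$ with $i\to j$ an arc of $H(u)$. Moreover, $u\le v$ if and only if $h_u\le h_v$ everywhere [BB, Lemma 2.1.4 and Theorem 2.1.5].
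2. Let $Q_{u,v}$ be the convex hull of the vectors $(x(1),\dots,x(n))$ for $x\in[u,v]$. Every nonempty face of $Q_{u,v}$ is $Q_{x,y}$ for some subinterval $[x,y]$ [TW, Theorem 4.1].
3. If $\dim Q_{u,v}=\ell(v)-\ell(u)$, then $Q_{x,y}$ is a face of $Q_{u,v}$ for every subinterval $[x,y]$ [LMP, Theorem 5.1].

**Proposition 2.1.** *Let $n\ge2$, and let $u\in S_n$ have $H(u)$ connected. Suppose that $A^+\cup A^-=[n]$ and $A^+\cap A^-=\{1,n\}$. For integers $1\le\xi<n$, put*
$$\operatorname{hi}(\xi)=u\bigl(\min\{a\in A^+:a>\xi\}\bigr),\qquad \operatorname{lo}(\xi)=u\bigl(\max\{a\in A^-:a\le\xi\}\bigr).$$
*Assume that*
$$\operatorname{lo}(\xi)\le u(i)<u(j)\le\operatorname{hi}(\xi)\quad\text{for every arc }i\to j\text{ of }H(u)\text{ and all }i\le\xi<j.\tag{$*$}$$
*Define $v(a)=\operatorname{hi}(a)$ for $a\in A^+\setminus\{n\}$, and $v(a)=\operatorname{lo}(a-1)$ for $a\in A^-\setminus\{1\}$.*

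*Then $v\in S_n$, $u<v$, and $[u,v]$ is isomorphic to the face lattice of $C(H(u))$. In particular, $F_{u,v}=Z_{H(u)}$.*

*Proof.* We have $v=u\gamma$, where $\gamma$ is the $n$-cycle that runs upwards through $A^+$ and returns downwards through $A^-$. Hence $v\in S_n$.

Connectedness and $(*)$ give $\operatorname{lo}(\xi)<\operatorname{hi}(\xi)$ for all $\xi$. Let
$$\Omega=\bigcup_{\xi=1}^{n-1}[\xi,\xi+1]\times[\operatorname{lo}(\xi),\operatorname{hi}(\xi)].$$
The pair $(\operatorname{lo},\operatorname{hi})$ starts at $(u(1),v(1))$ and ends at $(v(n),u(n))$. At each $1<a<n$, exactly one entry changes. If $a\in A^+$, then $\operatorname{hi}$ changes from $u(a)$ to $v(a)$. If $a\in A^-$, then $\operatorname{lo}$ changes from $v(a)$ to $u(a)$.

Consequently, $\Omega$ is a simple polygon whose $2n$ vertices are the points of $u$ and $v$. (Such polygons are known as permutominoes; compare [In].) Telescoping over the columns gives
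$$h_v-h_u=\mathbf 1_\Omega,$$
so $u<v$. For an arc $i\to j$, the function $h_{u\cdot(i\,j)}-h_u$ is the indicator of $[i,j]\times[u(i),u(j)]$. This rectangle lies in $\Omega$ by $(*)$. Thus every element covering $u$ is at most $v$.

We next compute $\ell(v)-\ell(u)$. Let $\chi(t)$ be $0,\frac12,1$ for $t<0$, $t=0$, $t>0$, respectively. For $x,y\in S_n$, put
$$\langle x,y\rangle=\sum_{i,j}\chi(j-i)\,\chi\bigl(x(i)-y(j)\bigr).$$
Then $\langle x,x\rangle=\ell(x)+n/4$. The pairing is symmetric, because $\chi(-t)=1-\chi(t)$ and each of the two factors sums to $n^2/2$. Also, $\langle x,y\rangle$ is the sum over $j$ of the average of $h_x$ at the four points $(j\pm\frac12,y(j)\pm\frac12)$. Therefore
$$\ell(v)-\ell(u)=\bigl(\langle v,v\rangle-\langle u,v\rangle\bigr)+\bigl(\langle v,u\rangle-\langle u,u\rangle\bigr)$$
is the sum of the interior angles of $\Omega$ divided by $2\pi$. This equals $n-1$.

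The vectors from $u$ to the atoms of $[u,v]$ are the vectors $(u(j)-u(i))(e_i-e_j)$, one for each arc of $H(u)$. By connectedness, they span the hyperplane of coordinate sum zero. Hence $\dim Q_{u,v}=n-1=\ell(v)-\ell(u)$.

By facts 2 and 3, the faces of $Q_{u,v}$ containing the vertex $u$ are exactly the $Q_{u,y}$ with $y\in[u,v]$. They form a poset isomorphic to $[u,v]$, in which edges correspond to atoms. This poset is the face lattice of the tangent cone at $u$. That cone is generated by the edge directions, so it is $C(H(u))$. ∎

## 3. Ladders

The **ladder** $\Lambda(d,m)$ consists of two directed paths, the *source rail* $x_0\to\dots\to x_{dm}$ and the *target rail* $y_0\to\dots\to y_{dm}$, together with *rungs* $x_{di}\to y_{di}$ for $0\le i\le m$.

Cell $i$ lies between rungs $i-1$ and $i$. Its boundary consists of two directed paths from $x_{d(i-1)}$ to $y_{di}$. Call a path or a cell tight if all its arcs are tight.

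**Lemma 3.1.** *A set $E$ of arcs of a ladder is closed if and only if, in each cell, both boundary paths are tight or neither is. In that case, $\operatorname{rk}E$ is $|E|$ minus the number of tight cells.*

*Proof.* The condition is clearly necessary. Assume that it holds.

Every cycle of the underlying graph bounds consecutive cells $i+1,\dots,j$ and consists of two directed paths with the same endpoints. If it can be traversed in $G_E$, then one of these paths is tight. If that path ends with rung $j$, apply the condition successively to cells $j,j-1,\dots,i+1$. If it begins with rung $i$, apply the condition in the opposite order. In both cases, all these cells are tight.

Thus $E$ is closed. The same argument shows that the tight cells form a basis of the cycle space of $E$, which gives the rank formula. ∎

In particular, every set of rail arcs is closed, and these sets contribute $(1+q)^{2dm}$ to $Z_{\Lambda(d,m)}$. Define
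$$g_{d,m}(q)=Z_{\Lambda(d,m)}(q)/(1+q)^{2dm}.$$
Record whether each successive rung is slack or tight. Lemma 3.1 gives the transfer-matrix formula
$$g_{d,m}=\begin{pmatrix}1&q\end{pmatrix}M_d^{\,m}\begin{pmatrix}1\\1\end{pmatrix},\qquad M_d=\begin{pmatrix}1&q(1-\eta)\\1-\eta&q(1-\eta)^2+\eta^2\end{pmatrix},\qquad\eta=\Bigl(\frac q{1+q}\Bigr)^d.\tag{3}$$
Here $\eta$ is the normalized weight of making all $d$ arcs of one rail within a cell tight.

Define $J_0=J_1=1$ and $J_k=J_{k-1}+qJ_{k-2}$. Then $I_m=J_{2m+2}$, so
$$I_0=1+q,\qquad I_1=1+3q+q^2,\qquad I_{m+1}=(1+2q)I_m-q^2I_{m-1}.\tag{4}$$
The matrix $(1+q)M_1=\left(\begin{smallmatrix}1+q&q\\1&q\end{smallmatrix}\right)$ has trace $1+2q$ and determinant $q^2$. By Cayley–Hamilton and the cases $m=0,1$,
$$Z_{\Lambda(1,m)}=(1+q)^mI_m.\tag{5}$$

## 4. Proof of Theorem A

### The digraph

Name the points of $u_m$, from left to right,
$$l_0,\dots,l_m,\quad b_1,t_1,\dots,b_m,t_m,\quad r_0,\dots,r_m.$$
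The heights of $l_i,r_i,b_j,t_j$ are $m+1+2i$, $m+2+2i$, $m+1-j$, $4m+3-j$, respectively.

Let $A^+$ consist of the positions of the $l_i$, the $t_j$ and $r_m$. Let $A^-$ consist of the positions of $l_0$, the $b_j$ and the $r_i$. The table lists all arcs of $H(u_m)$, together with the points whose heights can occur as $\operatorname{lo}$ and $\operatorname{hi}$ between their endpoints.

| Arc | $\operatorname{lo}$ | $\operatorname{hi}$ |
|---|---|---|
| $l_{i-1}\to l_i$ | $l_0$ | $l_i$ |
| $r_{i-1}\to r_i$ | $r_{i-1}$ | $r_m$ |
| $l_i\to r_i$ | $l_0$, any $b_j$, or $r_k$ with $k<i$ | $l_k$ with $k>i$, any $t_j$, or $r_m$ |
| $l_m\to t_j$ | $l_0,b_1,\dots,b_j$ | $t_1,\dots,t_j$ |
| $b_i\to r_0$ | $b_i,\dots,b_m$ | $t_i,\dots,t_m,r_m$ |
| $b_i\to t_j$ for $i\le j$ | $b_i,\dots,b_j$ | $t_i,\dots,t_j$ |

Condition $(*)$ holds in every row, and the permutation produced by Proposition 2.1 is $v_m$. Thus $F_{u_m,v_m}=Z_{H(u_m)}$.

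The first three rows form a ladder $\Lambda=\Lambda(1,m)$. The last three form a digraph $\Gamma$. Call the arcs $b_i\to t_j$ *chords*, and call the other $2m$ arcs of $\Gamma$ *spokes*. The two digraphs share only the vertices $l=l_m$ and $r=r_0$.

### Gluing the two parts

Assign a closed set of $\Lambda$ or $\Gamma$ one of four types, according to the directed paths that exist after adding the reverses of its tight arcs:

- type $0$: no path from $l$ to $r$ and none from $r$ to $l$;
- type $+$: a path from $l$ to $r$ only;
- type $-$: a path from $r$ to $l$ only;
- type $\pm$: paths in both directions.

Write $\Lambda_0,\Lambda_+,\Lambda_-,\Lambda_\pm$ and $\Gamma_0,\Gamma_+,\Gamma_-,\Gamma_\pm$ for the corresponding rank generating functions.

In types $+$ and $-$, every such path contains a slack arc. In type $\pm$, none does, by closedness. A simple directed cycle that uses both parts consists of a path from $l$ to $r$ in one part and a return path in the other.

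It follows that a union of closed sets of $\Lambda$ and $\Gamma$ is closed exactly when one type is $0$ or the two types agree. Ranks add, except that we subtract one when both types are $\pm$. Hence
$$F_{u_m,v_m}=\Lambda_0Z_\Gamma+(Z_\Lambda-\Lambda_0)\Gamma_0+\Lambda_+\Gamma_++\Lambda_-\Gamma_-+q^{-1}\Lambda_\pm\Gamma_\pm.\tag{6}$$

Put $B=(1+q)^{2m}$. We evaluate (6) using four observations.

**(a) $\Lambda_0+\Lambda_+=B=\Gamma_0+\Gamma_-$.**

In $\Lambda$, a path from $r$ to $l$ exists exactly when some rung is tight. In $\Gamma$, a path from $l$ to $r$ exists exactly when some chord is tight. Every set of rail arcs is closed in $\Lambda$, and every set of spokes is closed in $\Gamma$. These sets are forests, so their ranks equal their sizes.

**(b) $\Gamma_-=Y_m$ and $\Lambda_0=Y_m^*$.**

A set of spokes has type $0$ exactly when $j<i$ for every pair of tight spokes $l\to t_j$ and $b_i\to r$. Conditioning on the largest $j$ with $l\to t_j$ tight, if there is one, gives
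$$\Gamma_0=(1+q)^m+mq(1+q)^{m-1}.$$
Number the arcs of each rail $1,\dots,m$. A set of rail arcs has type $+$ exactly when every slack source-rail index is smaller than every slack target-rail index. Thus $\Lambda_+=q^{2m}\Gamma_0(1/q)$. Now apply (a).

**(c) $\Gamma_\pm=q\Gamma_-$.**

In type $\pm$, a chord is tight if and only if both spokes at its endpoints are tight, and at least one chord is tight. Such a set is therefore determined by its spokes, which form a set of type $-$.

Conversely, start with a set of type $-$ and add every chord whose two spokes are tight. The result is closed: it has one nontrivial component, all arcs inside that component are tight, and every other vertex is a source or a sink. The rank increases by one.

**(d) $\Gamma_0+\Gamma_+=(1+q)^mI_m^*-qB$.**

Add an arc $l\to r$ to $\Gamma$ and call the result $\Gamma'$. In the ordering
$$l,b_1,t_1,\dots,b_m,t_m,r,$$
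its arcs go from each source to each later sink.

A set of at least two vertices induces a connected subgraph exactly when it begins with a source and ends with a sink. Its *span* is the interval from its first vertex to its last. Two disjoint such sets have arcs in both directions exactly when their spans overlap. Hence closed sets correspond to families of such vertex sets with pairwise disjoint spans.

Scan the vertices in order, recording whether the current position is outside or inside a span. The transfer matrices for a source and a sink are, respectively,
$$\sigma=\begin{pmatrix}1&1\\0&1+q\end{pmatrix},\qquad\tau=\begin{pmatrix}1&0\\q&1+q\end{pmatrix}.$$
Therefore
$$Z_{\Gamma'}=\bigl(\sigma(\sigma\tau)^m\tau\bigr)_{11}=(1+q)^m\begin{pmatrix}1&1\end{pmatrix}\begin{pmatrix}1&1\\q&1+q\end{pmatrix}^{m}\begin{pmatrix}1\\q\end{pmatrix}=(1+q)^mI_m^*.$$
For the last equality, check $m=0,1$ and use Cayley–Hamilton together with the recurrence $I^*_{m+1}=(2+q)I_m^*-I_{m-1}^*$, which follows from (4).

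The closed sets containing $l\to r$ have a single span covering all vertices, and they contribute $qB$. The remaining closed sets are exactly the closed sets of $\Gamma$ of type $0$ or $+$. This proves (d).

By (a) and (c), equation (6) becomes
$$F_{u_m,v_m}=B(\Gamma_0+\Gamma_+)+B(Z_\Lambda-B)+(1+q)\Lambda_0\Gamma_-.$$
Substituting (b), (d) and (5) proves (1). For $m=1$ and $m=2$, the formula gives the rank sequences
$$1,7,17,17,7,1\qquad\text{and}\qquad1,14,74,208,343,343,208,74,14,1.$$

### The valley

Formula (1) is palindromic of degree $4m+1$. Write $F=F_{u_m,v_m}$ and $T=(1+q)^{3m}I_m$. By (a) and (b), we have $0\le Y_m,Y_m^*\le B$ coefficientwise. Hence, for $0<\theta<1$,
$$f_{2m}\le[q^{2m}]T+[q^{2m+1}]T\le\theta^{-2m-1}T(\theta).$$
Since $I_m(1)\ge2^{m+1}$, we also have $F(1)\ge2T(1)-2^{4m+1}\ge T(1)$.

Take $\theta=24/25$, so that $(8/5)^2=8/5+\theta$, and put $\varphi=(1+\sqrt5)/2$. The recurrence for $J_k$ gives $J_k(\theta)\le(8/5)^k$ and $J_k(1)\ge\varphi^{k-1}$. Therefore
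$$\frac{f_{2m}}{F(1)}\le\frac8{3\varphi}\left[\Bigl(\frac{49}{50}\Bigr)^3\frac{25}{9\varphi^2}\right]^m<2(0.9987)^m,$$
because the quantity in brackets is $0.99862\ldots$. Since $F(1)\le(4m+2)\max_jf_j$, this proves (2).

For $m\ge10^4$, the factor $(8m+4)(0.9987)^m$ is decreasing in $m$ and is at most $80004\,e^{-13}<1/5$. By palindromicity, the maximum coefficient occurs on both sides of the smaller central coefficients. So $F$ is not unimodal. ∎

## 5. Proof of Theorem B

### Preliminary lemmas

**Lemma 5.1.** *A family is universal if the following holds. For every $k\ge1$ and all positive $p_0,\dots,p_k$ with sum $1$, there are members $F_N$, real numbers $\alpha_N$ and a constant $c>0$ such that $(X_{F_N}-\alpha_N)/N$ converges in distribution to $\sum_tp_t\delta_{ct}$.*

*Proof.* The set of limits allowed in the definition of universality is invariant under increasing affine maps. It is weakly closed, by a diagonal argument in the Lévy metric. Measures whose support is a finite arithmetic progression with at least two terms are weakly dense. ∎

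**Lemma 5.2.** *Let $\lambda,\lambda'$ be nonzero real numbers with irrational ratio. For any real sequences $x_N,y_N$, there are integers $a_N=x_N+o(N)$ and $b_N=y_N+o(N)$ such that*
$$\lambda a_N+\lambda'b_N=\lambda x_N+\lambda'y_N+o(1).$$

*Proof.* Rounding $x_N$ and $y_N$ produces a bounded error. Since $\lambda\mathbb Z+\lambda'\mathbb Z$ is dense in $\mathbb R$, the numbers $\lambda i+\lambda'j$ with $|i|,|j|\le\sqrt N$ approximate all points of any fixed bounded interval uniformly to within $o(1)$. Use one of them to correct the error. ∎

**Lemma 5.3.** *Let $P$ be a finite poset that has distinct least and greatest elements and is a union of two chains. Let $G$ be an acyclic digraph whose reachability order is $P$. Then the face lattice of $C(G)$ is isomorphic to a Bruhat interval $[u,v]$ with $u$ and $v$ avoiding $321$. In particular, $F_{u,v}=Z_G$.*

*Proof.* The cone $C(G)$ is generated by the cover relations of $P$, so we may assume that $G$ is the Hasse diagram.

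Partition $P\setminus\{\hat0,\hat1\}$ into chains $K^+$ and $K^-$, and let $x\in K^+$ and $y\in K^-$. Form two shuffles of these chains. In the first, $x$ precedes $y$ unless $y<x$. In the second, $y$ precedes $x$ unless $x<y$. These rules do define shuffles: the relation $y<x$ persists when $x$ increases or $y$ decreases, and similarly for $x<y$.

After adding $\hat0$ and $\hat1$, we obtain two linear extensions whose intersection is $P$. Let $u\in S_n$, where $n=|P|$, send each position in the first extension to the corresponding position in the second. Then $H(u)\cong G$, which is connected.

Let $A^\pm$ be the sets of positions of $K^\pm\cup\{\hat0,\hat1\}$ in the first extension. Every position in $A^+$ is a left-to-right maximum of $u$, and every position in $A^-$ is a right-to-left minimum.

To check $(*)$, take an arc $i\to j$ and $i\le\xi<j$, and let $a$ be the least element of $A^+$ greater than $\xi$. If $a\ge j$, then $u(a)\ge u(j)$. If $a<j$, then $u(a)>u(i)$, and the cover property forces $u(a)>u(j)$. Thus $\operatorname{hi}(\xi)\ge u(j)$. The inequality for $\operatorname{lo}$ is symmetric.

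Proposition 2.1 now applies. Both $u$ and $v$ are increasing on each of $A^+\setminus\{n\}$ and $A^-\setminus\{1\}$, so they avoid $321$. ∎

### Growth rates of two ladders

For $q>0$, the matrix $M_d(q)$ in (3) has positive entries. Let $\rho_d(q)$ be its largest eigenvalue. By Perron–Frobenius,
$$g_{d,m}(q)=K_d(q)\rho_d(q)^m(1+o(1))\qquad(m\to\infty),\tag{7}$$
uniformly for $q$ near $1$, where $K_d$ is positive and continuous.

The characteristic equation is
$$\rho^2-\bigl(1+q(1-\eta)^2+\eta^2\bigr)\rho+\eta^2=0.$$
Solving it and differentiating at $q=1$ gives the following values.

| $d$ | $\rho_d(1)$ | $\rho_d'(1)/\rho_d(1)$ |
|---|---|---|
| $1$ | $(3+\sqrt5)/4=1.309\ldots$ | $\frac12-\frac1{\sqrt5}=0.052\ldots$ |
| $2$ | $(13+3\sqrt{17})/16=1.585\ldots$ | $1-\frac7{2\sqrt{17}}=0.151\ldots$ |

Put
$$\lambda_d=\log\rho_d(1)>0,\qquad\kappa_d=\frac{\rho_d'(1)}{\lambda_d\,\rho_d(1)}.$$
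We have $\lambda_2<2\lambda_1$, while the second logarithmic derivative is more than twice the first. Hence $\kappa_2>\kappa_1$.

The ratio $\lambda_1/\lambda_2$ is irrational. Otherwise, some positive power of $\rho_1(1)$ would lie in $\mathbb Q(\sqrt5)\cap\mathbb Q(\sqrt{17})=\mathbb Q$. But every such power differs from its Galois conjugate.

### The construction

Fix $p_0,\dots,p_k$ as in Lemma 5.1. By Lemma 5.2 and (7), for $1\le i\le k$ we can choose integers
$$m_i=N/\lambda_1+o(N),\qquad m_i'=N/\lambda_2+o(N)$$
such that
$$\frac{g_{2,m_i'}(1)}{g_{1,m_i}(1)}\longrightarrow\frac{p_i}{p_{i-1}}.\tag{8}$$

Take disjoint ladders $U_i=\Lambda(1,m_i)$ and $D_i=\Lambda(2,m_i')$. Let $R$ be their total number of rungs and $e$ their total number of rail arcs. Put $L=2R$.

Join the rails into two internally disjoint directed paths from a new vertex $\hat0$ to a new vertex $\hat1$:

- The first path passes through one rail of each of $U_1,D_1,U_2,D_2,\dots,U_k,D_k$, in that order. It uses the source rail of each $U_i$ and the target rail of each $D_i$.
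- The second path passes through the remaining rails, in the order $D_1,\dots,D_k,U_1,\dots,U_k$.

Before, between and after the rails on each path, insert a directed path of $L$ arcs, called a *buffer*. There are $4k+2$ buffers. Let $G$ be the resulting digraph, including all the rungs.

The digraph $G$ is acyclic. Indeed, a topological order lists the second path up to the end of its $D_k$ rail, then the interior of the first path, and then the rest of the second path. By Lemma 5.3, $Z_G$ is the rank generating function of a Bruhat interval of the required kind.

Call a set of arcs *good* if each buffer contains a slack arc. At most $(4k+2)2^{(4k+1)L+e+R}$ sets are not good. There are at least $(2^L-1)^{4k+2}2^e$ good closed sets, because the next lemma shows that every good set with no tight rung is closed. The proportion of closed sets that are not good is therefore $O(2^{R-L})=o(1)$. We may discard them when computing a limiting distribution.

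Call a ladder *active* if at least one of its rungs is tight.

**Lemma 5.4.** *A good set $E$ is closed if and only if its restriction to each ladder is closed and there is no pair $j\le i$ with both $U_j$ and $D_i$ active.*

*Proof.* Restrictions of closed sets are closed. Suppose that $U_j$ and $D_i$ are active, with $j\le i$. Follow the first path from $U_j$ to $D_i$, cross a tight rung of $D_i$ backwards, follow the second path to $U_j$, and cross a tight rung of $U_j$ backwards. This directed cycle of $G_E$ contains a buffer, and hence a slack arc. So $E$ is not closed.

Conversely, assume both conditions. Let $t$ be the largest index such that $D_t$ is active, with $t=0$ if there is none. Then $U_1,\dots,U_t$ and $D_{t+1},\dots,D_k$ are inactive. Assign levels to the rails as follows.

- On the first path, give the rail of $U_i$ level $2i-1$ and the rail of $D_i$ level $2i$.
- On the second path, give the rail of $D_i$ level $2i$ for $i\le t$, and the rail of $U_i$ level $2i-1$ for $i>t$.
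- Give the remaining rails of the second path strictly increasing levels in the interval $(2t,2t+1)$.

Levels strictly increase from rail to rail along both paths. They weakly increase along every rung, and they agree on the two rails of each active ladder.

A simple directed cycle of $G_E$ containing a slack arc has length at least three. If it uses a buffer arc, it must traverse that whole buffer, and it must do so forwards because $E$ is good. It therefore avoids $\hat0$ and $\hat1$. The levels then show that it uses no buffer at all. So it lies in a single ladder, which contradicts closedness of that restriction. ∎

For a good set $E$, no tight buffer arc lies on a cycle of the undirected graph $(V(G),E)$. Hence rank is additive over the ladders and buffers. Sorting by the index $t$ in the preceding proof, we find that the good closed sets have rank generating function $\Psi\Phi$, where
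$$\Psi=\bigl((1+q)^L-q^L\bigr)^{4k+2}(1+q)^e,\qquad\Phi=\sum_{t=0}^k\Phi_t,$$
and
$$\Phi_0=\prod_{i=1}^kg_{1,m_i},\qquad\Phi_t=(g_{2,m_t'}-1)\prod_{i<t}g_{2,m_i'}\prod_{i>t}g_{1,m_i}\quad(t\ge1).$$

Fix $s\in\mathbb R$. If $m=N/\lambda_d+o(N)$, then (7) gives
$$g_{d,m}(1)\to\infty,\qquad\frac{g_{d,m}(e^{s/N})}{g_{d,m}(1)}\to\exp(s\kappa_d).$$
Together with (8), this yields
$$\frac{\Phi(e^{s/N})}{\Phi(1)}\longrightarrow\sum_{t=0}^kp_t\exp\Bigl(s\bigl(k\kappa_1+t(\kappa_2-\kappa_1)\bigr)\Bigr).$$
By the continuity theorem for moment generating functions, $X_\Phi/N-k\kappa_1$ converges in distribution to $\sum_tp_t\delta_{(\kappa_2-\kappa_1)t}$.

Finally, $X_{\Psi\Phi}$ is distributed as the sum of independent copies of $X_\Psi$ and $X_\Phi$. The variable $X_\Psi$ counts successes in $O(N)$ fair independent trials, conditioned on an event whose probability tends to one. Its variance is thus $O(N)$, so $(X_\Psi-\mathbb EX_\Psi)/N\to0$ in probability. Since $\kappa_2>\kappa_1$, Lemma 5.1 proves Theorem B. ∎

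**Remark.** Let $P$ be the reachability order of $G$. The closed sets of rank $j$ correspond to the faces of codimension $j$ of the order polytope of $P\setminus\{\hat0,\hat1\}$ [St]. So the $f$-vectors of order polytopes of width-two posets also form a universal family.

## 6. Proof of Theorem C

Let $\Delta=(V,E)$ be a finite graph, with loops allowed. Define a simply-laced Coxeter group with generating set $V\sqcup E$ as follows. Put $m(x,y)=3$ when $y$ is an endpoint of the edge $x$, and let all other pairs of distinct generators commute.

For $T\subseteq V$ or $T\subseteq E$, let $w_T$ be the product of the commuting generators in $T$. For $T\subseteq V$, let $e(T)$ be the number of edges, including loops, whose endpoints all lie in $T$.

**Lemma 6.1.** *For $w=w_Ew_Vw_E$,*
$$P_w(q)=\sum_{T\subseteq V}q^{|V|-|T|}(1+q)^{2|E|-e(T)}.\tag{9}$$

*Proof.* For $U\subseteq V$, let $E(U)$ be the set of edges meeting $U$. Take $A\subseteq E(U)$ and put $z=w_Aw_U$. This is a product of distinct generators, so it has length $|A|+|U|$, and it determines $A$ and $U$.

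We claim that $z$ is the shortest element of its coset $zW_E$, where $W_E$ is the parabolic subgroup generated by $E$. It suffices to show that $z(\alpha_x)$ is a positive root for each $x\in E$ [BB, §§2.4 and 4.2].

If $x\notin E(U)$, then both $w_U$ and $w_A$ fix $\alpha_x$. If $x$ has an endpoint $y\in U$, then $w_U(\alpha_x)$ has coefficient $1$ at $\alpha_y$. Applying $w_A$ does not change this coefficient, so the resulting root is positive. This proves the claim.

The cosets $zW_E$ are therefore disjoint, and all the words $w_Aw_Uw_{A'}$ with $A\subseteq E(U)$ and $A'\subseteq E$ are reduced. In particular, $w_Ew_Vw_E$ is reduced, and all these words are subwords of it.

Conversely, every subword of $w_Ew_Vw_E$ has the form $w_Aw_Uw_{A'}$ with $A,A'\subseteq E$. It lies in one of our cosets, because the generators in $A\setminus E(U)$ can be moved to the right. The subword property [BB, Theorem 2.2.2] now gives
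$$P_w(q)=\sum_{U\subseteq V}q^{|U|}(1+q)^{|E(U)|+|E|}.$$
Substituting $T=V\setminus U$ proves (9). ∎

Formula (9) describes how to sample $X_{P_w}$. Choose $T\subseteq V$ with probability proportional to the *weight* $2^{-e(T)}$. Then add to $|V|-|T|$ the number of successes in $2|E|-e(T)$ fair independent trials. For any sequence of graphs with $|E|=o(N^2)$, Chebyshev's inequality gives
$$X_{P_w}=|V|+|E|-\Bigl(|T|+\frac{e(T)}2\Bigr)+o(N)\quad\text{in probability.}\tag{10}$$

Fix positive $p_0,\dots,p_k$ with sum $1$, and put $c=\log_2(3/2)$. This number is irrational and lies in $(0,1)$. By Lemma 5.2, for $0\le t\le k$ we can choose integers
$$a_t=c(t+1)N+o(N),\qquad b_t=(k+1-t)N+o(N)$$
such that
$$z_t:=2^{a_t}(3/2)^{b_t}=(p_t+o(1))\,z,\qquad\text{where }z=(3/2)^{(k+2)N}.$$

Let $V=V_0\sqcup\dots\sqcup V_k$. The part $V_t$ consists of $a_t$ vertices without loops and $b_t$ vertices with one loop each, and it has no other internal edges. The subsets of $V_t$ then have total weight $z_t$. Call a subset of $V$ *mixed* if it meets at least two parts.

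**Lemma 6.2.** *The edges between different parts can be chosen so that $|E|=O(N^{3/2})$ and the mixed sets have total weight $o(z)$.*

*Proof.* We use a first-moment argument, in the spirit of the random graph constructions of [DFJ]. Join each pair of vertices in different parts independently with probability $N^{-1/2}$. Put $\omega=1-\frac12N^{-1/2}$. The expected weight of $T$ is
$$2^{-\#\{\text{loops in }T\}}\ \omega^{\sum_{s<t}|T\cap V_s|\,|T\cap V_t|}.$$

Since $|V|=O(N)$ and $z$ grows exponentially, we can fix $\varepsilon>0$ so small that $V$ has only $o(z)$ subsets of size at most $(k+1)\varepsilon N$. Each of them has weight at most $1$.

Every other mixed set has more than $\varepsilon N$ elements in some $V_t$, and at least one element outside $V_t$. The expected total weight of these sets is at most
$$\sum_{t=0}^kz_t\Bigl[(1+\omega^{\varepsilon N})^{|V|}-1\Bigr]=o(z),$$
because $\omega^{\varepsilon N}\le\exp(-\varepsilon\sqrt N/2)$.

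The expected number of edges is $O(N^{3/2})$. By Markov's inequality, there is a graph for which both the total mixed weight and the number of edges are at most three times their expectations. ∎

Use the graphs from Lemma 6.2. Up to $o(1)$ in total variation, the random set $T$ is obtained as follows. Choose $t$ with probability $p_t$. Then include the vertices of $V_t$ independently, with probability $1/2$ for a vertex without a loop and $1/3$ for a vertex with a loop.

Given $t$, the variable $|T|+e(T)/2$ has variance $O(N)$ and mean
$$\frac{a_t}2+\frac32\cdot\frac{b_t}3=\frac{k+1+c-(1-c)t}{2}\,N+o(N).$$
By (10), there are real numbers $\alpha_N$ such that
$$\frac{X_{P_w}-\alpha_N}{N}\longrightarrow\sum_{t=0}^kp_t\,\delta_{(1-c)t/2}\quad\text{in distribution.}$$
Lemma 5.1 now proves Theorem C. ∎

## References

[BB] A. Björner and F. Brenti, *Combinatorics of Coxeter Groups*, Graduate Texts in Mathematics 231, Springer, 2005.

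[BE] A. Björner and T. Ekedahl, On the shape of Bruhat intervals, *Ann. of Math.* 170 (2009), 799–817.

[Br] F. Brenti, Some open problems on Coxeter groups and unimodality, arXiv:2410.09897.

[Bu] G. Burrull, Palindromic Poincaré polynomials in $B_n$, arXiv:2607.07659.

[BGH] G. Burrull, T. Gui and H. Hu, Asymptotic log-concavity of dominant lower Bruhat intervals via Brunn–Minkowski inequality, arXiv:2311.17980.

[DLLW] A. Divoux, M. Larson, C. Lowen and S. Wang, Matroid flat counts can have many peaks, arXiv:2608.07342.

[DFJ] M. Dyer, A. Frieze and M. Jerrum, On counting independent sets in sparse graphs, *SIAM J. Comput.* 31 (2002), 1527–1541.

[Ga] C. Gaetz, A counterexample to a log-concavity conjecture of Brenti, arXiv:2608.13836.

[In] F. Incitti, Permutation diagrams, fixed points and Kazhdan–Lusztig $R$-polynomials, *Ann. Comb.* 10 (2006), 369–387.

[LMP] E. Lee, M. Masuda and S. Park, Toric Bruhat interval polytopes, *J. Combin. Theory Ser. A* 179 (2021), 105387.

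[St] R. P. Stanley, Two poset polytopes, *Discrete Comput. Geom.* 1 (1986), 9–23.

[Sn] D. Stanton, Unimodality and Young's lattice, *J. Combin. Theory Ser. A* 54 (1990), 41–53.

[TW] E. Tsukerman and L. Williams, Bruhat interval polytopes, *Adv. Math.* 285 (2015), 766–810.
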